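\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{utheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\ii}{\mathfrak i}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fz}{\mathfrak z}
\newcommand{\E}{\mathcal E}\newcommand{\K}{\mathcal K}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\pd}{\partial}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
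\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}{\bf Exceptional Fibers over Radical Points}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

In this paper we prove that a one-parameter family of smooth projective
varieties acquires extra algebraic cycles at only finitely many radical
values $\sqrt[N]{\gamma}$ of the parameter. Both $N$ and $\gamma$ are allowed
to vary.

Let $S$ be a smooth, geometrically connected curve over a number field
$K\subset\bar\Q\subset\C$, and let
$$ f:X\to S $$
be smooth and projective with geometrically connected fibers. Fix a degree
$i$, and let $G$ be the identity component of the Zariski closure of the
monodromy group of $R^if_*\Q$. We call $s\in S(\bar\Q)$ {\it exceptional} if
the motivic Galois group of $H^i(X_s)$, in the sense of Andr\'e \cite{A}, does
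not contain $G$. This is the case, for instance, if a tensor power of
$H^i(X_s)$ contains an algebraic class with infinite monodromy orbit. The
exceptional points may be dense in $S(\C)$, as they are for a Lefschetz pencil
of quartic surfaces.

Fix also a non-constant function $x\in K(S)$. We call $s$ {\it $d$-radical} if
$x(s)\neq0,\infty$ and
$$ [K(x(s)^N):K]\le d\qquad\text{for some } N\ge1. $$
Even for $d=1$, these points have unbounded degree and unbounded height.

\begin{utheorem}
For each $d$, only finitely many $d$-radical points are exceptional. If
$G(\R)$ has no compact factor and $\ell$ is a sufficiently large prime, then
the $\ell$-adic Galois image at all but finitely many $d$-radical points is
open in the image of $\pi_1(S)$.
\end{utheorem}

In particular, the Picard number of $X_s$ jumps at only finitely many points
for which $x(s)$ lies in a given subgroup of $\bar\Q^*$ of finite rank. This is
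a statement of Mordell--Lang type for the Noether--Lefschetz locus of an
arbitrary family.
\vskip 10pt

The problem comes from the asymptotic theory of period maps. The orbit theorems
of Schmid \cite{Sch}, and their counterparts for admissible variations of mixed
Hodge structure such as \cite{P}, led to the algebraicity of each component of
the Hodge locus \cite{CDK,BPS}. The Zilber--Pink conjecture for admissible
variations \cite{Kl} asks how these countably many components are distributed.
Our theorem is of this kind, since $x(s)$ is a root of unity exactly when the
Hodge--Tate variation with period $\log x$ splits at $s$. For general
variations, the known results mainly concern components of positive dimension
\cite{BKU}, or bases not defined over $\bar\Q$ \cite{KT}.

As for points, Serre \cite[\S10.6]{Se} and Andr\'e \cite{A} obtained
non-exceptional ones from Hilbert's irreducibility theorem. Maulik and Poonen
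\cite{MP} showed that the jumping locus of the Picard number is $p$-adically
nowhere dense, and Baldi, Binyamini and Urbanik \cite{BBU} showed that
algebraic Hodge generic points are dense. The closest earlier result is the
theorem of Cadoret and Tamagawa \cite{CT}, which gives finiteness among points
of bounded degree. We use their theorem, and our contribution is to bound the
degree. For roots of unity, one should also compare the cyclotomic
irreducibility theorem of Dvornicich and Zannier \cite{DZ}.

Several ideas in the proof have earlier sources. Bounding the ramification of
special points by means of $p$-adic periods goes back to Coleman \cite{Co}.
Crystalline transport of cycle classes is the method of \cite{MP}. Sen
operators over $p$-adic varieties are studied in \cite{He}, and the use of
purity to average Hodge--Tate weights is borrowed from \cite{LV}.

The theorem falls short of the Zilber--Pink conjecture in several respects. The
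base is a curve, the fibers are projective, and Hodge classes are controlled
only when they are motivated. The proof is not effective.
\vskip 10pt

The paper is organized as follows. In \S2 we attach a Galois-stable line to each
$\ell$-adic point at which inertia is too small. In \S3 we use the limiting
Frobenius structure to extend this line over a residue disc, and so dispose of
points which stay in a closed subdisc, including those near a singular fiber.
The remaining points tend to the Gauss point. We treat the wildly ramified ones
in \S4 and the tamely ramified ones in \S5. In both cases the obstruction comes
from the mixed variation obtained by adjoining $\log x$. The theorem is proved
in \S6.

\section{Preliminaries}

We are free to enlarge $K$, to shrink $S$ and to pass to a finite cover of $S$.
We therefore assume that the monodromy group is Zariski dense in $G$, that
$x:S\to\mathbb G_m$ is \'etale, and that $f$ extends to a projective semistable
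family over the smooth completion $\bar S$ \cite{KKMS}. By Deligne's theorem,
$G$ is semisimple. Let $\fg_\Q$ be its Lie algebra.

Let $V=R^if_*\Q_\ell$, and let $(D,F,\nabla)$ be the relative de Rham
cohomology. Write $\pd$ for both $x\,d/dx$ and $\nabla_{x\,d/dx}$. A {\it
tensor construction} is one built from sums, tensor products, duals and
exterior powers. The {\it weights} of a filtered space are the integers $k$
with $\gr_F^k\ne0$, so that $\Q_\ell(1)$ has weight $-1$. For Frobenius weights
we shall say ``pure''.

Choose $m$ so large that $\fg_\Q$ is the annihilator of the space
\begin{equation}\label{W}
 W=\bigoplus_{j\le m}\big(H^i(X_s)^{\otimes j}\big)^G .
\end{equation}
The same formula defines $\fg=\fg_\Q\otimes\Q_\ell\subset\End V$ and
$\fg_\dR\subset\End D$. By the global invariant cycle theorem, $W$ is the image
of the cohomology of smooth completions of fiber powers of $X$. Hence $W$ and
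$\fg_\Q$ are motives. Moreover, the de Rham comparison isomorphisms used below
are compatible with pull-backs and products, and so carry $\fg$ to $\fg_\dR$.

Let $M_s$ be the motivic Galois group of $H^i(X_s)$, with Lie algebra $\fm_s$.
We recall from \cite{A} that $M_s(\Q_\ell)$ contains an open subgroup of the
Galois image, and that $M_s$ is the Mumford--Tate group when $X_s$ is an abelian
variety. The de Rham comparison respects cycle classes and Poincar\'e duality
\cite[Appendix]{Ts}, and hence motivated correspondences. The Hodge--Tate
weights of a motive are therefore the weights of its Hodge filtration.

\begin{utheorem}[Cadoret--Tamagawa, \cite{CT}]
Let $\rho$ be an $\ell$-adic representation of $\pi_1(S)$ whose geometric image
has perfect Lie algebra. Then for each $B$ there are only finitely many points
$s$ with $[K(s):K]\le B$ at which the Galois image is not open in the image of
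$\rho$.
\end{utheorem}

Next, let $\K$ be the filtered connection with basis $e_0,e_1$ and
$$ \pd e_0=e_1,\qquad \pd e_1=0,\qquad F^{-1}=\K,\qquad
   F^0=\langle e_0\rangle,\qquad F^1=0. $$
It underlies an admissible variation with values in the classifying space of
\cite[Example (2.7)]{P}. Let $\fz_\dR\subset\End\K$ be the line spanned by the
map $e_0\mapsto e_1\mapsto0$. It has weight $-1$. The monodromy of $\K$ is given
by the winding number of $x$, which is not identically zero.

\begin{lemma}\label{prod}
The monodromy group of $D\oplus\K$ is Zariski dense in $G\times\Ga$.
\end{lemma}
\begin{proof}
The closure maps onto both factors. Since $G$ is perfect, the derived group of
the closure is $G\times\{0\}$.
\end{proof}

Let $T$ be a tensor construction of $D\oplus\K$ and let $k\in\Z$. Let
$P\subset T^\vee$ be the annihilator of $F^kT$, and let $P^\nabla$ be the
subconnection generated by $P$. Define
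$$ T^{[k]}=(P^\nabla)^\perp\subset F^kT . $$
Over any differential extension of $K(S)$, a $\pd$-stable subspace of $F^kT$ is
killed by $P,\pd P,\pd^2P,\dots$, and so lies in $T^{[k]}$.

\begin{lemma}\label{line}
Let $\Lambda$ be a line of weight $k$ in the fiber of $T$ at a field-valued
point of $S$. If $\Lambda\subset T^{[k]}$, then
$\gr^j_F(\fg_\dR\oplus\fz_\dR)$ annihilates $\gr_F^k\Lambda$ for every $j<0$.
\end{lemma}
\begin{proof}
By Lemma \eqref{prod}, $\fg_\dR\oplus\fz_\dR$ preserves every subconnection of
$T$. It therefore maps $\Lambda$ into $T^{[k]}\subset F^kT$, which has zero image
in $\gr^{k+j}_FT$.
\end{proof}

We now fix the local setting of \S\S3--5. Let $\ell$ be an odd prime, larger
than $\deg x$ and unramified in $K$. We take $\ell$ so large that, at each place
above it:
\begin{itemize}
\item $\bar S$ has a smooth model in which $\bar S-S$ extends to an \'etale
divisor, and the semistable family extends to a semistable family over this
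model.
\item $x$ remains an \'etale map to $\mathbb G_m$ on the reduction of $S$.
\end{itemize}
Fix an embedding $K\to\bar\Q_\ell$, with completion $K_\ell$, and a finite
extension $L$ of $K_\ell$. Let $C$ be the completion of $\bar\Q_\ell$, with
$|\ell|=1/\ell$.

The Berkovich curve of $\bar S$ consists of the Gauss point $\xi$ and the open
residue discs. On each disc we choose a coordinate $z$ which comes from the model
over an unramified field, and which vanishes at the puncture if the disc contains
one. A sequence in $S(\bar\Q_\ell)$ tends to $\xi$ if and only if each closed
subdisc $|z|\le\rho<1$ contains only finitely many of its terms. Let $\E$ be the
completion of $L(S)$ at $\xi$, and $C_\xi$ a completed algebraic closure of $\E$.

For $s\in S(\bar\Q_\ell)$, the Hodge--Tate decomposition identifies
$V_s\otimes C$ with $\gr_FD_s\otimes C$. Let $\Theta_s$ act by $k$ on
$\gr^k_F$. Let $\ii_s\subset\End V_s$ be the Lie algebra of the image of
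inertia. If $\Omega$ is an extension of $\Q_\ell$ and
$\Theta\in\End V\otimes\Omega$, the {\it hull} of $\Theta$ is the smallest
$\Q_\ell$-subspace of $\End V$ whose $\Omega$-span contains $\Theta$.

\begin{utheorem}[Sen, \cite{Sen}]
The hull of $\Theta_s$ is $\ii_s$.
\end{utheorem}

\begin{definition}
Let $\fg_s^-\subset\fg\otimes C$ be the sum of the negative eigenspaces of
$\ad\Theta_s$. The point $s$ is {\it deficient} if
$\fg^-_s\not\subset\ii_s\otimes C$, that is, if $\fg/(\fg\cap\ii_s)$ has a
negative weight.
\end{definition}

\begin{lemma}\label{def}
Let $s$ be deficient, let $j=\dim\ii_s$, and put $T=\bigwedge^j\End D$. Let
$\Lambda_s\subset T_s$ be the de Rham line of the Galois-stable line
$\bigwedge^j\ii_s$, and let $k$ be its weight. Then
$\Lambda_s\not\subset T^{[k]}$.
\end{lemma}
\begin{proof}
Otherwise $\fg_s^-$ annihilates $\bigwedge^j\ii_s$ by Lemma \eqref{line}, and so
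normalizes $\ii_s\otimes C$. Since $\Theta_s\in\ii_s\otimes C$, this gives
$\fg^-_s=[\Theta_s,\fg_s^-]\subset\ii_s\otimes C$.
\end{proof}

Only finitely many pairs $(j,k)$ can occur, so in \S3 and \S4 we regard $T$ and
$k$ as fixed.

\section{Limiting Structures on Residue Discs}

Logarithmic de Rham cohomology extends $D$ to a bundle on $\bar S$, on which
$\nabla$ has logarithmic poles with nilpotent residues. Fix a residue disc,
defined over the unramified field $K_0$. The fiber $D_0$ at $z=0$ is the
log-crystalline cohomology of the special fiber. It carries a semilinear
Frobenius $\varphi$ and the residue $N$ of $\nabla$, which is zero if the disc
has no puncture. By Dwork's trick, each $v_0\in\ker N$ is the value at $z=0$ of
a unique horizontal section on the whole open disc. The same holds for tensor
constructions.

We use the semistable comparison theorem in the following form
\cite{HK,Ni,CN}. For a proper, vertical, fine and saturated log smooth model of
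Cartier type, $D_{\rm st}$ of the \'etale cohomology is the Hyodo--Kato
cohomology of the special fiber. This identification respects $\varphi$ and the
monodromy operator, and is compatible with the de Rham comparison through the
Hyodo--Kato isomorphism.

\begin{lemma}\label{flat}
Let $s\in S(\bar\Q_\ell)$ lie in the disc. Then the de Rham line of any
Galois-stable line in a tensor construction of $V_s$ is spanned by $v(s)$, where
\begin{description}
\item{$(a)$} $v$ is a horizontal section on the whole disc, with coefficients in
a finite unramified extension of $K_0$;
\item{$(b)$} $v(0)$ spans a $\varphi$-stable line.
\end{description}
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the ring of integers of $K_0(s)$, with uniformizer $\varpi$
and maximal unramified subring $\mathcal O_0$. Expanding in Teichm\"uller digits,
write $z(s)=\tilde z(\varpi)$ with $\tilde z\in u\,\mathcal O_0[[u]]$. The
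pull-back of the semistable family to $\mathcal O$ is a model of the kind just
described.

Let $R$ be the completed divided power envelope of
$\mathcal O_0[u]\to\mathcal O$, $u\mapsto\varpi$. By base change, the rational
log-crystalline cohomology of this model over $R$ is $\tilde z^*D$, with the
pulled back connection. Its fiber at $u=0$, which is the Hyodo--Kato cohomology,
is therefore $D_0\otimes_{K_0}\mathcal O_0[1/\ell]$. The monodromy operator is a
non-zero multiple of $N$.

The Hyodo--Kato isomorphism is the value at $u=\varpi$ of the unique
$\varphi$-equivariant section of $\tilde z^*D\to\tilde z^*D|_{u=0}$. This section
intertwines the residue with $\nabla_{u\,d/du}$. It thus sends $v_0\in\ker N$ to
the horizontal section with initial value $v_0$, which is $\tilde z^*v$. Hence
the Hyodo--Kato isomorphism sends $v_0$ to $v(s)$.

All of this passes to tensor constructions. Finally, $D_{\rm st}$ of a
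Galois-stable line is a line stable under $\varphi$ and $N$, and the nilpotent
operator $N$ vanishes on it.
\end{proof}

\begin{theorem}\label{disc}
The deficient points in a closed subdisc $|z|\le\rho<1$ have bounded degree over
$\Q_\ell$.
\end{theorem}
\begin{proof}
Let $s$ be such a point, and let $v$ be the section attached to $\Lambda_s$ by
Lemma \eqref{flat}. We first bound the field of coefficients of $v$.

Let $h=[K_0:\Q_\ell]$, and let $\Phi$ be the linear operator $\varphi^h$ on $T_0$.
After an unramified extension of scalars, $\varphi^h=\Phi\otimes\sigma$, where
$\sigma$ is the Frobenius over $K_0$. Some power of $\sigma$ fixes $v(0)$, so
$v(0)$ is an eigenvector of some power of $\Phi$. Choose $m_0\ge1$ which kills
every root of unity that is a ratio of eigenvalues of $\Phi$. Then $v(0)$ is an
eigenvector of $\Phi^{m_0}$, and so its line is stable under $\sigma^{m_0}$.
After scaling, $v$ is defined over the unramified extension $K_1/K_0$ of degree
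$m_0$.

Choose finitely many sections $\omega$ of $P$, defined over $K_0$ and regular on
the disc, which span $P$ generically. Each $\langle v,\omega\rangle$ vanishes at
$s$, because $v(s)\in F^kT$. They do not all vanish identically, since $v$ would
then take values in $T^{[k]}$, contrary to Lemma \eqref{def}.

Thus $z(s)$ is a zero of a non-zero member of a fixed finite dimensional
$K_1$-space of functions analytic on $|z|\le\rho$. The number of zeros is locally
constant on the compact unit sphere of this space, and hence bounded. By the
Weierstrass preparation theorem, so is $[K_1(s):K_1]$.
\end{proof}

\section{Wild Radicals}

In this section we show that a horizontal section which lies in $F^kT$ along a
large enough $\mu_{\ell^b}$-orbit near $\xi$ must lie in $T^{[k]}$. We regard $P$
and $P^\nabla$ as vector spaces over $L(S)$.

\begin{lemma}\label{log}
Let $\lambda$ be an indeterminate, and let $J$ be the smallest $L(S)$-subspace of
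$P^\nabla[\lambda]$ which contains $P$ and is stable under $\pd-\lambda$. Then,
for every $n$,
$$ P^\nabla[\lambda]=J+\lambda^nP^\nabla[\lambda]. $$
\end{lemma}
\begin{proof}
Embed $L$ in $\C$ over $K$. The horizontal sections of
$(P^\nabla[\lambda]/\lambda^n,\pd-\lambda)$ are $\exp(\lambda\log x)$ times those
of $\pd$. By Lemma \eqref{prod}, the Zariski closure of the monodromy contains
all the operators $\exp(c\lambda)$. Hence the image of $J$ is stable under
$\lambda$. It maps onto $P^\nabla$ modulo $\lambda$, and Nakayama's lemma applies.
\end{proof}

Parallel transport from $x$ to $\zeta x$ is given by Taylor's formula
\begin{equation}\label{taylor}
 R_\zeta\omega=\sum_{n\ge0}(\zeta-1)^n\binom{\pd}{n}\omega,
 \qquad \zeta\in\mu_{\ell^\infty}.
\end{equation}
The Gauss--Manin connection is overconvergent \cite[Th\'eor\`eme 5]{Be}. Hence
for each $\zeta$ and each $\omega\in P^\nabla$, the series converges uniformly on
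a neighborhood of $\xi$. Moreover, by the theorem of Dwork and Robba \cite{DR},
there is an integer $r$ such that
\begin{equation}\label{growth}
 \Big|\binom{\pd}{n}\omega\Big|_\xi=O(n^r)\qquad\text{for all }\omega\in P^\nabla.
\end{equation}

\begin{theorem}\label{span}
The vectors $R_\zeta\omega$, with $\omega\in P$ and $\zeta\in\mu_{\ell^\infty}$,
span $P^\nabla\otimes C_\xi$.
\end{theorem}
\begin{proof}
Let $w$ be a linear form on $P^\nabla\otimes C_\xi$ which kills these vectors. For
$\omega\in P^\nabla$, define a locally analytic distribution $\mu_\omega$ on
$\Z_\ell$ by
$$ \int\binom yn d\mu_\omega(y)=w\Big(\binom\pd n\omega\Big). $$
For $g\in L(S)$, define $\nu_g$ in the same way from the elements
$\binom\pd ng\in C_\xi$. These elements are bounded, because $x$ is \'etale modulo
$\ell$, so $\nu_g$ is a measure. From the definition and Leibniz' rule,
\begin{equation}\label{rules}
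 \mu_{\pd\omega}=y\,\mu_\omega,\qquad \mu_{g\omega}=\nu_g*\mu_\omega,\qquad
 \int\zeta^y\,d\mu_\omega=w(R_\zeta\omega).
\end{equation}

Fix a power $q$ of $\ell$. Define an additive map $\Psi_q$ from
$P^\nabla[\lambda]$ to the continuous functions on $\Z_\ell$ by
$$ \Psi_q(\omega\lambda^j)(a)=\int_{a+q\Z_\ell}(y-a)^j\,d\mu_\omega(y). $$
By \eqref{rules},
$$ \Psi_q(g\eta)=\nu_g*\Psi_q(\eta),\qquad
   \Psi_q((\pd-\lambda)\eta)(a)=a\,\Psi_q(\eta)(a). $$
If $\omega\in P$, then $\mu_\omega$ kills each character $\zeta^y$, and hence every
locally constant function. So $\Psi_q(P)=0$, and therefore $\Psi_q(J)=0$.

To estimate $\Psi_q$, consider the function equal to $((y-a)/q)^j$ on
$a+q\Z_\ell$ and to zero elsewhere. By Amice's theorem \cite{Am}, its $n$th Mahler
coefficient is divisible by $\lfloor n/q\rfloor!$. Together with \eqref{growth},
this gives
\begin{equation}\label{amice}
 |\Psi_q(\omega\lambda^j)(a)|
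 \le c_\omega\,q^{-j}\sup_n\,(n+1)^r\big|\lfloor n/q\rfloor!\big|
 \le c'_\omega\,q^{r-j},
\end{equation}
with constants independent of $a$ and $q$.

Now let $\omega\in P^\nabla$. By Lemma \eqref{log}, we have
$\omega\equiv\lambda^{r+1}\eta$ modulo $J$, for some $\eta$ independent of $q$.
Hence $\Psi_q(\omega)=O(1/q)$ uniformly in $a$, by \eqref{amice}. Since
$$ w(\omega)=\sum_{a=0}^{q-1}\Psi_q(\omega)(a), $$
the ultrametric inequality gives $|w(\omega)|=O(1/q)$. Thus $w=0$.
\end{proof}

Let $L^t$ denote the maximal tamely ramified extension of $L$.

\begin{corollary}\label{wild}
Suppose that $s_n\to\xi$, and that the conjugates of $x(s_n)$ over $L^t$ include
$x(s_n)\mu_{\ell^{b_n}}$, where $b_n\to\infty$. Then $s_n$ is not deficient for
large $n$.
\end{corollary}
\begin{proof}
Choose a basis $R_{\zeta_1}\omega_1,\dots,R_{\zeta_h}\omega_h$ of
$P^\nabla\otimes C_\xi$ as in Theorem \eqref{span}. Its determinant with respect to
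a rational basis is analytic near $\xi$ and non-zero at $\xi$. So these sections
form a basis of the fiber of $P^\nabla$ at $s=s_n$ once $n$ is large.

Fix $\rho<1$ with $|\zeta_j-1|\le\rho$ for all $j$. For large $n$, the disc
$$ \Delta=\{\,|x/x(s)-1|\le\rho\,\} $$
avoids the images of the punctures and of the poles of the $\omega_j$. The cover
$x^{-1}(\Delta)\to\Delta$ is then finite \'etale of degree less than $\ell$, so its
Galois closure has degree prime to $\ell$. It is therefore trivial over $C$
\cite[\S6.3]{Bk}. The sheet through $s$ is connected and does not contain $\xi$,
so it lies in one residue disc.

The stabilizer of $\Delta$ in the pro-$\ell$ group $\Gal(\bar\Q_\ell/L^t)$ permutes
fewer than $\ell$ sheets, and so fixes each of them. Consequently the point $s^{(j)}$
of our sheet above $\zeta_jx(s)$ is conjugate to $s$ over $L^t$.

Suppose that $s$ is deficient, and let $v$ be the section attached to $\Lambda_s$
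by Lemma \eqref{flat}. It is defined over an unramified field and lies in $F^kT$ at
$s$. Hence it lies in $F^kT$ at each $s^{(j)}$. By \eqref{taylor},
$$ \langle v,R_{\zeta_j}\omega_j\rangle(s)=\langle v,\omega_j\rangle(s^{(j)})=0 . $$
Thus $v(s)\in T^{[k]}$, contrary to Lemma \eqref{def}.
\end{proof}

\section{Tame Radicals}

The conjugates of a tame radical are too far apart to be compared by parallel
transport. Instead, we show that the gradings $\Theta_s$ have a limit at $\xi$, and
study the hull of the limit.

\begin{theorem}\label{tame}
Suppose that $s_n\to\xi$, and that $x(s_n)^{e_n}\in L$ with $e_n$ prime to $\ell$.
Then $s_n$ is not deficient for large $n$.
\end{theorem}

We first recall the relative comparison theorem. Let $A$ be the affinoid
$L$-algebra of the complement in $\bar S$ of small open discs around the punctures.
Let $\hat A$ be the completion of its universal finite \'etale cover, and $\pi$ the
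covering group. We trivialize $V$ on this cover.

Choose compatible systems $\epsilon$ and $x^\flat$ of $\ell$-power roots of $1$ and
of $x$, with $\epsilon$ primitive, and put $t=\log[\epsilon]$. Let $\chi$ be the
cyclotomic character, and define $a:\pi\to\Z_\ell$ by
$g(x^\flat)=\epsilon^{a(g)}x^\flat$. By \cite[\S6 and Theorem 8.8]{Sc}, there is a
$\pi$-equivariant isomorphism
\begin{equation}\label{comp}
 V\otimes\mathcal O\mathbb B_\dR\cong D\otimes\mathcal O\mathbb B_\dR
\end{equation}
which respects filtrations and connections. Since $dx/x$ is a basis of the
differentials, $\gr^0\mathcal O\mathbb B_\dR$ is the polynomial ring
$\hat A[\delta]$, where
\begin{equation}\label{delta}
 \delta=t^{-1}\log([x^\flat]/x),\qquad g(\delta)=\chi(g)^{-1}(\delta+a(g)).
\end{equation}
Taking $\gr^0$ in \eqref{comp} transports the grading of $\gr_FD$ to a
$\pi$-invariant element
$$ \Theta(\delta)\in\End V\otimes\hat A[\delta]. $$
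This construction is functorial in the de Rham local system, and it can be
specialized in two ways.
\begin{description}
\item{$(1)$} Let $\tilde s:\hat A\to C$ be a $C$-linear lift of a point $s$. Then
$\Theta_s$ is the value at $\tilde s$ of $\Theta(\delta(\tilde s))$, where
$\delta(\tilde s)\in C$ is the class of $t^{-1}\log([x^\flat(\tilde s)]/x(s))$.
\item{$(2)$} A lift $\hat A\to C_\xi$ of $\xi$ maps $\mathcal O\mathbb B_\dR$ to the
de Rham period ring of $\E$ \cite{Br}, whose $\gr^0$ is $C_\xi[\delta]$. Thus $V$
is a de Rham representation of $\Gamma=\Gal(\bar\E/\E)$, with associated filtered
connection $D\otimes\E$. By \cite{Br}, such representations are closed under
subobjects and tensor constructions, compatibly with the associated filtered
connections.
\end{description}

Define
$$ \Sigma=\{\,\delta_0\in C\mid \chi(g)g(\delta_0)-\delta_0\in\Z_\ell
   \text{ for all } g\in\Gal(\bar\Q_\ell/L)\,\}. $$
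By Tate's theorem $C(1)$ has no Galois invariants. So $\Sigma$ embeds in the finitely
generated $\Z_\ell$-module of continuous cocycles with values in $\Z_\ell(1)$. In
particular, $\Sigma$ is compact.

\begin{lemma}\label{gauss}
Let $\delta_0\in\Sigma$, and let $\Theta_\xi$ be the value of $\Theta(\delta_0)$ at a
lift of $\xi$. Let $\fh$ be the hull of $\Theta_\xi$, and let
$\fg^-_\xi\subset\fg\otimes C_\xi$ be the sum of the negative eigenspaces of
$\ad\Theta_\xi$. Then $\fg^-_\xi\subset\fh\otimes C_\xi$.
\end{lemma}
\begin{proof}
Put $a_0(g)=\chi(g)g(\delta_0)-\delta_0$, and let $U$ be the extension of $\Q_\ell$ by
$\Q_\ell(1)$ with cocycle $a-a_0$. The extension with cocycle $a$ is de Rham, with
period $\log([x^\flat]/x)$. The constant extension with cocycle $a_0$ is de Rham, as
is every extension of $\Q_\ell$ by $\Q_\ell(1)$ over $L$. Hence $U$ is de Rham, and its
filtered connection is isomorphic to $\K$. Let $\fz\subset\End U$ be the line
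corresponding to $\fz_\dR$.

Let $\fn$ be the Lie algebra of the Zariski closure of the image of $\Gamma$ in
$GL(V\oplus U)$. By Chevalley's theorem, this closure is the stabilizer of a line in a
tensor construction. The associated line $\Lambda\subset T\otimes\E$ is stable under
$\pd$. If $k$ is its weight, it therefore lies in $T^{[k]}$. Apply Lemma
\eqref{line}, and specialize the graded form of \eqref{comp} at $\delta=\delta_0$. We
obtain
\begin{equation}\label{big}
 \fg_\xi^-\oplus(\fz\otimes C_\xi)\subset\fn\otimes C_\xi .
\end{equation}

The character $\chi$ has infinite image on $\Gamma$, so $\fz=[\fn,\fz]$. A linear Lie
algebra and its algebraic envelope have the same derived algebra, so $[\fn,\fn]$ lies
in the $\ell$-adic Lie algebra of the image of $\Gamma$. Hence some $g_1\in\Gamma$ acts
trivially on $V$ and by a non-trivial unipotent element on $U$. In other words,
$\chi(g_1)=1$ and $b=a_0(g_1)-a(g_1)\ne0$.

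From now on, evaluate the coefficients of $\Theta(\delta)$ at the chosen lift of
$\xi$. By \eqref{delta}, the invariance of $\Theta(\delta)$ gives
\begin{equation}\label{equi}
 (\mathrm{Ad}(g)\otimes g)\,\Theta(\delta_0)=\Theta\big(\delta_0+a_0(g)-a(g)\big),
 \qquad g\in\Gamma .
\end{equation}
Taking $g=g_1^j$ shows that $\Theta(\delta_0+jb)\in\fh\otimes C_\xi$ for all $j\in\Z$.
Since $\Theta(\delta)$ is a polynomial, it lies in $\fh\otimes C_\xi[\delta]$. A second
use of \eqref{equi} now shows that $\mathrm{Ad}(g)\fh\subset\fh$ for every
$g\in\Gamma$. So $\fh$ is stable under $\fn$, and \eqref{big} yields
$$ \fg^-_\xi=[\fg^-_\xi,\Theta_\xi]\subset\fh\otimes C_\xi .\qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \eqref{tame}]
Passing to a subsequence, suppose that every $s_n$ is deficient. Choose lifts
$\tilde s_n$, and put $\delta_n=\delta(\tilde s_n)$ and $\ii_n=\ii_{s_n}\subset\End V$.
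With $c=x(s_n)^{e_n}\in L$, the element $e_n\delta_n$ is the class of
$t^{-1}\log([c^\flat]/c)$, which lies in $\Sigma$. As $e_n$ is an $\ell$-adic unit,
$\delta_n\in\Sigma$.

The tensors $W$ of \eqref{W} form a local system pulled back from $L$. By
functoriality, $\Theta(\delta)$ preserves $W$, and acts on it by a constant operator
$\Theta_W\in\End W\otimes C$. Let $\fb$ be the Lie algebra of endomorphisms of $V$
which preserve $W$ and act on it through the hull of $\Theta_W$. Then
$\Theta(\delta)\in\fb\otimes\hat A[\delta]$. Formation of the hull commutes with linear
maps, and the kernel of $\fb\to\End W$ is $\fg$. Hence
\begin{equation}\label{b}
 \fb=\fg+(\text{the hull of any value of }\Theta).
\end{equation}
In particular, $\fb/\ii_n=\fg/(\fg\cap\ii_n)$.

By compactness, we may assume that:
\begin{itemize}
\item $\delta_n\to\delta_0\in\Sigma$;
\item $\ii_n$ tends to a subalgebra $\ii$ in a Grassmannian of $\fb$;
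\item a fixed integer $\kappa<0$ is a weight of every $\fb/\ii_n$.
\end{itemize}
Let $\tilde\xi$ be a cluster point of the $\tilde s_n$ in the compact Berkovich
spectrum of $\hat A$. It lies above $\xi$, and we use it to define $\Theta_\xi$ and
$\fh$. Note that if $\phi_n\to\phi$ in $\hat A$ and $\phi_n(\tilde s_n)=0$ for all $n$,
then $\phi(\tilde\xi)=0$.

Choose a complement $\mathfrak c$ to $\ii$ in $\fb$. For large $n$, let
$p_n:\fb\to\mathfrak c$ be the projection along $\ii_n$. Apply the preceding remark to
the coordinates of $p_n\Theta(\delta_n)$, and to
$$ \det\big(\kappa-p_n\circ\ad\Theta(\delta_n)|_{\mathfrak c}\big). $$
We find that $\Theta_\xi\in\ii\otimes C_\xi$, and that $\kappa$ is an eigenvalue of
$\ad\Theta_\xi$ on $(\fb/\ii)\otimes C_\xi$.

The first statement means that $\fh\subset\ii$. By \eqref{b}, the map
$\fg\to\fb/\ii$ is therefore onto. By Lemma \eqref{gauss}, it kills $\fg^-_\xi$. So
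$\ad\Theta_\xi$ has no negative eigenvalue on $(\fb/\ii)\otimes C_\xi$, which
contradicts the second statement.
\end{proof}

\section{The Finiteness Theorem}

In this section we combine the three local results and prove the theorem stated in \S1.

\begin{theorem}[Finiteness Theorem]\label{main}
Let $f:X\to S$, $i$ and $x$ be as in \S1, and let $d\ge1$.
\begin{description}
\item{$(i)$} Only finitely many $d$-radical points of $S$ are exceptional.
\item{$(ii)$} Suppose that $G(\R)$ has no compact factor, and let $\ell$ be a
sufficiently large prime. Then for all but finitely many $d$-radical points $s$, the
image of $\Gal(\bar\Q/K(s))$ in $GL(V_s)$ is open in the image of $\pi_1(S)$.
\end{description}
\end{theorem}

To separate the wild radicals from the tame ones, we use the following fact from Kummer
theory.

\begin{lemma}\label{kummer}
Let $E\subset\bar\Q_\ell$ be a field containing $\mu_\ell$, and let $y$ have order
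$\ell^b$ in $\bar\Q_\ell^*/E^*$. Then the set of conjugates of $y$ over $E$ is
$y\mu_{\ell^b}$.
\end{lemma}
\begin{proof}
Let $b\ge1$ and $c=y^{\ell^b}$. If $c$ were an $\ell$th power in $E$, then
$y^{\ell^{b-1}}$ would lie in $E$, because $\mu_\ell\subset E$. So it is not, and since
$\ell$ is odd, $Y^{\ell^b}-c$ is irreducible.
\end{proof}

\begin{theorem}[Local Degree Bound]\label{local}
For each finite extension $L$ of $K_\ell$, the deficient points $s$ for which some
positive power of $x(s)$ lies in $L$ have bounded degree over $L$.
\end{theorem}
\begin{proof}
We may assume that $\mu_\ell\subset L$. Suppose that $s_n$ is a sequence of such points
whose degrees tend to infinity. By Theorem \eqref{disc}, $s_n\to\xi$. The field $L^t$
contains all roots of order prime to $\ell$ of elements of $L$. So the order of $x(s_n)$
modulo $(L^t)^*$ is a power $\ell^{b_n}$. By Lemma \eqref{kummer} and Corollary
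\eqref{wild}, the $b_n$ are bounded, say by $b$.

Choose $e_n$ prime to $\ell$ such that $y_n=x(s_n)^{e_n\ell^b}\in L^t$ has $\ell$-power
order $\ell^{c_n}$ modulo $L^*$. By Lemma \eqref{kummer}, $\mu_{\ell^{c_n}}\subset L^t$,
so the $c_n$ are bounded as well. Hence the $x(s_n)^{e_n}$ have bounded degree over $L$,
and all lie in one finite extension of $L$. Theorem \eqref{tame}, applied over that
extension, gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \eqref{main}]
At an exceptional point the Galois image is not open, since an open image would force
$\fg\subset\fm_s\otimes\Q_\ell$. By the theorem of Cadoret and Tamagawa, it therefore
suffices in both parts to consider $d$-radical points of large degree.

Let $s$ be $d$-radical, with $K'=K(x(s)^N)$ of degree at most $d$ over $K$. Call an
embedding $\tau:K(s)\to\bar\Q_\ell$ {\it deficient} if $\tau s$ is a deficient point of
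the family obtained by base change along $\tau|_K$. We claim that the number of
deficient embeddings is bounded by a constant $B$ independent of $s$.

Indeed, $\Q_\ell$ has only finitely many extensions of each degree, so all the fields
$\tau K'$ lie in one finite extension $L$. By Theorem \eqref{local}, all the deficient
points $\tau s$ are then defined over one finite extension $L'$. If two deficient
embeddings agree on $K'$, their values on $x(s)$ differ by a root of unity in $L'$. So
we may take $B=d\,[K:\Q]\cdot\deg x\cdot\#\mu(L')$.

To prove $(i)$, suppose that $[K(s):\Q]>B$, and choose a non-deficient embedding. Its
inertia algebra lies in $\fm_s\otimes\Q_\ell$, so the motive
$$ \fg_\Q/(\fg_\Q\cap\fm_s) $$
has no negative weights. It is pure of weight zero, and so has Hodge type $(0,0)$. Thus
$\fm_s\otimes\C$ contains $\fg_\C^{p,-p}$ for all $p\ne0$. These spaces generate the sum
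of the simple factors of $\fg_\C$ which are not of type $(0,0)$. Being defined over $\Q$,
the algebra $\fm_s$ contains every $\Q$-simple factor of $\fg_\Q$ which is not of type
$(0,0)$.

On a $\Q$-simple factor of type $(0,0)$, the monodromy would preserve both a lattice and
a definite form. It would act through a finite group, contrary to its Zariski density in
$G$. Hence $\fg_\Q\subset\fm_s$, and $s$ is not exceptional.

To prove $(ii)$, let $\fa_s$ be the Lie algebra of the image of $\Gal(\bar\Q/K(s))$, and
put $Q=\fg/(\fg\cap\fa_s)$. Let $w_\tau$ be the sum of the weights of $Q$ at $\tau$. The
transfer of the character $\det Q$ to $\Gal(\bar\Q/\Q)$ is Hodge--Tate of weight
$\sum_\tau w_\tau$. It is therefore the corresponding power of the cyclotomic character,
times a character of finite order. By the Weil conjectures $Q$ is pure of weight zero, so
\begin{equation}\label{sum}
 \sum_\tau w_\tau=0 .
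\end{equation}
For every $\tau$ we have $w_\tau\ge-i\dim\fg$, and for non-deficient $\tau$ all the
weights of $Q$ are non-negative. By \eqref{sum}, at most $Bi\dim\fg$ embeddings have
$w_\tau>0$. So if $[K(s):\Q]>B(1+i\dim\fg)$, there is an embedding at which all the
weights of $Q$ vanish. At this embedding, $\fa_s\otimes C$ contains every non-zero weight
space of $\fg\otimes C$.

Since $G(\R)$ has no compact factor, no simple factor of $\fg_\C$ has type $(0,0)$. The
Lie algebra $\gr_F\fg_{\dR,s}$ is therefore generated by its non-zero weight spaces. This
property does not depend on the field of scalars, so it holds for $\fg\otimes C$. Hence
$\fg\subset\fa_s$. Finally, the Galois image at $s$ has finite index in the image of
$\pi_1(S)$ modulo the geometric image. It is therefore open.
\end{proof}

\begin{corollary}
Let $\mathcal R$ be the set of $d$-radical points, or the set of points at which $x$ takes
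values in a given subgroup of $\bar\Q^*$ of finite rank. Then for all but finitely many
$s\in\mathcal R$:
\begin{description}
\item{$(a)$} $X_s$ has the same geometric Picard number as the generic fiber.
\item{$(b)$} If $X$ is an abelian scheme, then $X_s$ has the generic Mumford--Tate group.
\end{description}
\end{corollary}
\begin{proof}
Each element of a group of finite rank has a power in a fixed number field, so the second
case is contained in the first. At a non-exceptional point, every motivated class in a
tensor construction of $H^i$ is fixed by $G$. By the theorem of the fixed part, it remains
a Hodge class on every fiber. Part $(a)$ follows from the case $i=2$ and the Lefschetz
$(1,1)$ theorem. Part $(b)$ follows from the case $i=1$, because Hodge classes on abelian
varieties are motivated \cite{A}.
\end{proof}

For example, in a Lefschetz pencil $F_0+xF_1=0$ of surfaces of degree at least four in
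$\mathbb P^3_K$, the member with $x=\sqrt[N]{\gamma}$ has Picard number one, apart from
finitely many values of $x$, as $\gamma$ runs over $K^*$ and $N$ over the positive integers.
\vskip 10pt

We close with two examples which limit possible extensions of Theorem \eqref{main}.

\begin{example}
The radicals cannot be nested. Singular moduli generate solvable extensions of $\Q$, and
each of them is an exceptional value of $x=j$ for a non-isotrivial family of elliptic curves.
\end{example}

\begin{example}
The theorem does not hold for all geometric variations of mixed Hodge structure. The
extension $H_1(\mathbb G_m,\{1,x\})$ of $\Q(0)$ by $\Q(1)$ has infinite monodromy, but it
splits whenever $x$ is a root of unity. Lemma \eqref{prod} fails for this variation, since
$\log x$ is already one of its periods.
\end{example}

\end{document}
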